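# The fat minor conjecture for graphs whose cycle space is generated by short cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite or infinite graph whose cycle space is generated by cycles of bounded length. We prove that if $G$ excludes a finite graph $X$ as a fat minor, then $G$ is quasi-isometric to a graph with no $X$ minor. This settles a conjecture of Albrechtsen. The target graph can always be chosen planar, and a forest if $X$ is planar. In particular, the coarse Kuratowski conjecture holds for these graphs, which include all hyperbolic graphs, and for all simply connected length spaces.

## 1. Introduction

A *$K$-fat model* of a finite graph $X$ in a graph $G$ is a family of nonempty connected vertex sets $W_a$, for $a\in V(X)\cup E(X)$, such that $W_e$ meets $W_v$ whenever $v$ is an end of $e$, and all other pairs are at distance at least $K$. The $W_v$ are the *branch sets*. Each $W_e$ can be taken to be a path between two branch sets.

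Georgakopoulos and Papasoglu [12] conjectured that every graph with no $K$-fat $X$ is quasi-isometric to a graph with no $X$ minor. This holds for certain $X$, including $K_4$ [6] and $K_{2,t}$ [4], but it is false in general [9]. It fails for $K_{2,2,2}$ and $K_6$ [3]. Excluding a fat grid does not even force quasi-isometry to graphs excluding any fixed minor [2]. The *coarse Kuratowski conjecture* of [12] asserts that excluding a fat $K_5$ and a fat $K_{3,3}$ forces quasi-isometry to a planar graph.

Albrechtsen [1, Conjecture 5.3] conjectured that the fat minor conjecture holds for every $X$ when the binary cycle space of $G$ is generated by cycles of length at most $\kappa$, with constants depending on $X$, $K$ and $\kappa$. She singled out the coarse Kuratowski problem for this class, and proved a coarse Menger theorem for it.

Beyond the special graphs $X$ known in full generality, the best previous results need symmetry and bounded degree.

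* Albrechtsen and Hamann [5] proved the conjecture for planar $X$ when $G$ is locally finite and quasi-transitive.
* MacManus [13] proved it for non-planar $X$ when $G$ is a locally finite Cayley graph of a finitely presented group.

We prove the whole conjecture, with a stronger conclusion and linear dependence on $K$ and $\kappa$. A map $f$ is a *$\lambda$-quasi-isometry* if its image is $\lambda$-dense and
$$d(u,v)/\lambda-\lambda\le d(f(u),f(v))\le\lambda d(u,v)+\lambda .$$
We call an infinite graph *planar* if all its finite subgraphs are planar. For countable graphs this is the usual notion.

**Theorem 1.** *For every finite graph $X$ there is a constant $C$ with the following property. Let $G$ be a graph whose cycle space is generated by cycles of length at most $\kappa$, and suppose $G$ has no $K$-fat $X$. Then $G$ is $C\max(K,\kappa)$-quasi-isometric to a planar graph with no $X$ minor. If $X$ is planar, this graph can be chosen to be a forest.*

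**Corollary 2.** *Each of the following is either quasi-isometric to a planar graph or contains every finite graph as a $K$-fat minor for every $K$:*

1. *a graph whose cycle space is generated by cycles of bounded length, for example a Gromov hyperbolic graph;*
2. *a length space $Y$ with $H_1(Y;\mathbb F_2)=0$, for example a CAT(0) space or a simply connected Riemannian manifold.*

Part 1 was open even for locally finite quasi-transitive graphs; see [12, Conjecture 9.3] and [5, Section 7]. We do not settle the coarse Kuratowski conjecture for arbitrary graphs.

**Method.** The starting point is the cycle-space argument of Diestel and Müller [10, Section 4]: if short cycles generate the cycle space, then a separator with two connected sides is coarsely connected. See also Timár [14] and, for the form used here, [5, Lemma 5.1]. Diestel and Müller apply this to the small separators of a tree-decomposition. We apply it to the level sets of distance functions, which can be arbitrarily large.

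Sections 3 and 4 show that one very fat $K_{3,3}$ forces a fat clique of any prescribed size. Section 5 shows that without a fat $K_{3,3}$ the separators have non-crossing cyclic orders. Section 6 assembles these orders into a drawing in which only nearby objects meet. We then use the following theorem. A *string graph* is an intersection graph of path-connected subsets of the plane.

**Theorem D** (Davies [8, Theorem 1.1]). *For every finite string graph $S$ there is a planar graph $\Pi$ on the same vertex set with $d_S/23660800\le d_\Pi\le162\,d_S$.*

## 2. Rings and links

**In Sections 2–6, $G$ is connected and its cycle space is generated by triangles.** Distances are measured in $G$, and numerical parameters are positive integers. We freely use that a minor of a $K$-fat minor is a $K$-fat minor.

Given a nonempty connected set $B$, call $h=d(\cdot,B)$ the *height*. A *ring at level $j$* is a component of $G[h=j]$. A path is *vertical* if $h$ decreases by one at each step. For a vertical path $P$, let $P[a,b]$ be its part with heights in $[a,b]$.

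**Lemma 3.** *Every component of $G[h\ge j]$ contains exactly one ring at level $j$.*

*Proof.* It contains at least one, and the case $j=0$ is clear. Let $R$ be a ring at level $j\ge1$, and let $F$ be the set of edges between $R$ and level $j-1$. Every triangle has zero or two edges in $F$. Hence every closed walk uses $F$ an even number of times.

Suppose a path in $G[h\ge j]$ joins $R$ to another ring at level $j$. Step down from both ends and close the walk in the connected graph $G[h<j]$. This walk uses $F$ exactly once, a contradiction. ∎

**Lemma 4.** *Let $P_i$ $(i\in I)$ be finitely many vertical paths, pairwise at distance at least $4K$, that meet a common ring at level $\mu$. There is a tree $\tau$ on $I$ with the following property. For each subtree $\tau'$ with at least two vertices, there is a connected set $L(\tau')$ with heights in $[\mu-K,\mu+K]$ whose distance from $P_i$ is exactly $K$ if $i$ is a leaf of $\tau'$, and at least $K$ if $i\notin\tau'$.*

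*Proof.* Let $Z_i$ be the $K$-neighbourhood of $P_i$. Join $i$ to $k$ if the ring contains a $Z_i$–$Z_k$ path with no inner vertex in any $Z_l$. The resulting graph on $I$ is connected. Let $\tau$ be a spanning tree.

To form $L(\tau')$, take one such path for each edge of $\tau'$. For each non-leaf $i$ of $\tau'$, add $P_i[\mu-K,\mu+K]$ and geodesics of length $K$ joining it to the ends in $Z_i$ of the chosen paths. ∎

A model of a bipartite graph with sides $\mathcal A,\mathcal B$ is *$w$-straight at $\mathcal A$* if it is $10w$-fat, its edge sets are paths, and the following holds. For each edge $e$ with end $a\in\mathcal A$, the vertices of $W_e$ within distance $w$ of $W_a$ form an initial segment $P_e$, along which the distance from $W_a$ is $0,1,\dots,w$.

Every $12w$-fat model can be made $w$-straight. On each edge path, take the last vertex within distance $w$ of $W_a$, and replace the part before it by a geodesic from $W_a$.

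## 3. From $K_{3,m}$ to cliques

The arguments in this section are finite, metric versions of arguments familiar from Halin's grid theorem and from the pebble-pushing method of [7].

**Lemma 5.** *Given $K,N,m$ and $M\ge2$, the following holds for all large $w$. Let $I\subseteq\{1,\dots,m\}$ with $|I|\ge M^3$. Let $P_i$ $(i\in I)$ be vertical paths of length $w$, pairwise at distance at least $4K$, whose top ends lie in one ring at level $j$. Then either $G$ has a $K$-fat $K_{M,M}$, or there are*

* *a set $I'\subseteq I$ of size $M$, and*
* *$N$ levels in $[j-w+10K,\,j-10K]$, pairwise at least $10K$ apart,*

*such that for each of these levels $\mu$ and all $k<l$ in $I'$ there is a **rung**: a connected set with heights in $[\mu-2K,\mu+2K]$ that meets $P_k$ and $P_l$ and is at distance at least $K$ from every $P_i$ with $i\in I'\setminus[k,l]$.*

*Proof.* By Lemma 3, Lemma 4 applies at every level that the paths meet. If $w$ is large, the same tree $\tau$ occurs at $\max(M,N)$ levels spaced as required. Root $\tau$. Its ancestor order has an antichain of size $M$ or a chain of size $M^2$.

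An antichain is the set of leaves of the subtree $\tau'$ that it spans. Its paths $P_i$ and the sets $L(\tau')$ at $M$ levels are then the branch sets of a $K$-fat $K_{M,M}$. The edges are geodesics of length $K$.

A chain of size $M^2$ has a monotone subsequence $I'$ of size $M$, by the Erdős–Szekeres theorem. For $k<l$ in $I'$, let $\tau'$ be the $k$–$l$ path in $\tau$. Adding to $L(\tau')$ geodesics of length $K$ to $P_k$ and $P_l$ gives a rung. ∎

The second outcome passes to subsets of $I'$. It yields the following $K$-fat *ladder*. The branch sets are the segments $P_i[\mu-3K,\mu+3K]$, for $i\in I'$ and the chosen levels $\mu$. The edges are the stretches of $P_i$ between successive segments, and one rung at each level. The rungs run cyclically through the $M-1$ pairs of consecutive elements of $I'$. If $N=n(M-1)$, contracting each path in blocks of $M-1$ levels gives an $n\times M$ grid.

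**Proposition 6.** *For every finite planar graph $X$ and every $K$ there is $D$ such that, if $G$ has no $K$-fat $X$ and $h=d(\cdot,o)$ for a vertex $o$, then every ring has diameter at most $D$.*

*Proof.* Choose $M$ so that $X$ is a minor of both $K_{M,M}$ and the $M\times M$ grid. Take $w$ from Lemma 5 with $m=M^3$ and $N=M(M-1)$. A ring of sufficiently large diameter has level at least $w$. Being connected, it contains $m$ vertices pairwise at distance at least $2w+4K$. Apply Lemma 5 to vertical paths from these vertices. Either outcome gives a $K$-fat $X$. ∎

**Proposition 7.** *For all $t,K$ there are $m,K'$ such that, if $G$ has a $K'$-fat $K_{3,m}$, then it has a $K$-fat $K_t$.*

*Proof.* Let $Y$ be the tree consisting of three legs of length $t$ at a common centre. Let $Y_M$ be its Cartesian product with the $M$-vertex path. We first show that $Y_M$ has a $K_t$ minor for large $M$.

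Put $t$ tokens on the first leg. A move slides one token to an unoccupied neighbour. We can make any two tokens adjacent by sending them to the second leg and all others to the third, and we can then undo these moves. Do this for every pair.

Record the $n$th position in the $n$th copy of $Y$, giving the token that is about to move both its current and its next vertex. The traces of the tokens are disjoint, connected and pairwise adjacent. Fix such an $M\ge\max(t,2)$.

Put $m=M^{27}$ and $N=(t+1)(M-1)$, take $w$ large, and let $K'=12w$. Make the model of $K_{3,m}$ $w$-straight at its three-vertex side, with branch sets $W_1,W_2,W_3$ there. For the height $d(\cdot,W_i)$, the initial segments $P_{i1},\dots,P_{im}$ are vertical. Their top ends are joined at heights at least $w$ through the rest of the model, so they lie in one ring.

Apply Lemma 5 for $i=1,2,3$ in turn, reducing the index set to sizes $M^9$, $M^3$ and $M$. If we obtain $K_{M,M}$ we are done. Otherwise we have three ladders on the same $M$ indices. They lie within distance $w$ of $W_1,W_2,W_3$ respectively, so they are far apart.

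For each remaining index $k$, add a central branch set. It consists of the $k$th branch set on the other side of the model and the parts of its three edge paths beyond the $P_{ik}$. Join it to the three ladders by the top stretches of the $P_{ik}$. This model is $K$-fat. Contracting the ladders to grids, and their top rows into the central sets, gives $Y_M$. ∎

## 4. From $K_{3,3}$ to $K_{3,m}$

We now fill the cycles of a fat $K_{3,3}$ with triangles. Mac Lane's counting argument for non-planarity will force the fillings to branch.

**Proposition 8.** *For all $m,K$ there is $K'$ such that, if $G$ has a $K'$-fat $K_{3,3}$, then it has a $K$-fat $K_{3,m}$.*

*Proof.* Put
$$\lambda=4000m,\quad b=10K,\quad \sigma=1+b\lambda^{19},\quad a=5m\sigma,\quad w=a\lambda^{19}+4\sigma,\quad K'=12w.$$
Take a model of $K_{3,3}$ that is $w$-straight at one side $\mathcal A$, with other side $\mathcal B$. Suppose $G$ has no $K$-fat $K_{3,m}$.

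Let $x(v)$ be the distance from $v$ to the union of the $\mathcal A$-branch sets, and let $y(v)$ be its distance to the whole model. For $S\subseteq\mathbb R^2$, let $G_S$ be induced by the vertices with $(x,y)\in S$. A *rectangle* will mean a nondegenerate axis-parallel rectangle with integer corners, contained in
$$Q_0=[2\sigma,\,w-2\sigma]\times[1,\sigma].$$
For a vertex of $G_{Q_0}$, every nearest vertex of the model has $\sigma\le x\le w-\sigma$, so it lies on an initial segment $P_e$. These segments are $10w$ apart. Thus, for each rectangle $Q$, every component of $G_Q$ *belongs* to a unique edge $e$ of $K_{3,3}$.

**Degrees and sheets.** Extend $(x,y)$ affinely to edges and triangles. Each triangle maps into a unit lattice square. For a finite set $z$ of triangles, let $\partial z$ be its boundary modulo 2, and let $z|U$ be the set of its triangles contained in $U$. For a generic point $p$, let $\deg(z,p)\in\mathbb F_2$ count the triangles of $z$ whose images contain $p$.

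> (†) Let $S$ be a product of two closed, possibly unbounded, intervals with integer ends, and let $U$ be a union of components of $G_S$. As $p$ moves generically in the interior of $S$, the value $\deg(z|U,p)$ changes once for each crossing with the image of an edge of $\partial z$ in $U$, and not otherwise.

Indeed, for any set of triangles the degree changes exactly across its boundary edges, since this holds for a single triangle. Moreover, if an edge of $U$ lies in a triangle not contained in $U$, then that edge maps into a side of $S$.

Let $\mathcal Z$ consist of the finite sets $z$ of triangles with $\partial z$ contained in the model. For a rectangle $Q$, a component $U$ of $G_Q$, and $z\in\mathcal Z$, the degree of $z|U$ is constant inside $Q$ by (†). Call it $\deg_U(z)$. Call $U$ a *sheet over $Q$* if $\deg_U(z)=1$ for some $z\in\mathcal Z$. We use three facts.

* A sheet over $Q$ contains a sheet over every rectangle $Q'\subseteq Q$, by additivity of the degree at a point of $Q'$.
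* On a sheet over $I\times J$, the function $x$ takes every integer value in $I$, since the triangles of the sheet cover all generic points of $I\times J$.
* Suppose $Q'\subseteq Q$ leaves a margin $r$ on every side. Vertices of $G_{Q'}$ in different components of $G_Q$ are at distance at least $2r$, since every path between them leaves $G_Q$.

**Step 1. Over a rectangle $Q$ of width at least $a$ and height at least $b$, at most two sheets belong to any edge $e$.**

Suppose there are three. Choose $Q'=I'\times[r,r+1]\subseteq Q$ with margin $3K$ and width at least $4m\sigma$. The three sheets contain sheets $U_1,U_2,U_3$ over $Q'$, pairwise at distance at least $6K$. Choose integers $x_1,\dots,x_m\in I'$ spaced $4\sigma$ apart.

For each $i,k$, take a geodesic to the model from a vertex of $U_i$ with $x=x_k$. It ends on $P_e$. Let $E_{ik}$ be its part with $y\ge r-K$; this has length at most $2K$. Let $Y_k$ be the union of the parts with $y\le r-K$ of the three geodesics for $k$, together with the segment $|x-x_k|\le\sigma$ of $P_e$.

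The set $Y_k$ is connected and is at distance at least $K$ from each $U_i$. On $Y_k$ and on $E_{ik}$ we have $|x-x_k|\le\sigma$. Hence the $U_i$, $Y_k$ and $E_{ik}$ form a $K$-fat $K_{3,m}$, a contradiction.

**Step 2. A rectangle over which sheets do not split.**

For $0\le k\le19$, let $n_k$ be the largest number of sheets over a rectangle of size $a\lambda^k\times b\lambda^k$. Then $18\ge n_0\ge\dots\ge n_{19}\ge0$, so $n_k=n_{k-1}=:n$ for some $k$. Choose $Q$ attaining $n_k$, and divide it into $\lambda\times\lambda$ equal cells.

Every rectangle formed from these cells has exactly $n$ sheets. So for two such rectangles $Q''\subseteq Q'$, inclusion is a bijection between their sheets.

Delete the outermost cells of $Q$ to obtain $Q^\circ=I^\circ\times J^\circ$. Its sheets $U^1,\dots,U^n$ lie in different components of $G_Q$, so they are pairwise at distance at least $K$. For a rectangle $Q'\subseteq Q^\circ$ formed from cells, let $U^i(Q')$ be its sheet inside $U^i$. Write $I_s$ for the $x$-interval of the $s$th column of $Q$.

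**Step 3. Every row branches.**

Fix the $y$-interval $J$ of a row of $Q^\circ$. Define a bipartite multigraph $\Gamma$ as follows. Its *left nodes* are the components of $G[x\le\max I_4,\ y\in J]$. Its *right nodes* are the components of $G[x\ge\min I_4,\ y\in J]$. Each sheet over $I_4\times J$ is an edge joining the two nodes that contain it.

A left node lies within distance $w$ of a unique $\mathcal A$-branch set. On a right node we have $x>y$. So it lies within distance $\sigma$ of a unique set consisting of a $\mathcal B$-branch set and its three edge paths. Sending each sheet to the edge it belongs to therefore defines a graph homomorphism $\Gamma\to K_{3,3}$.

We claim that the induced map on cycle spaces is onto. Let $\gamma$ be a cycle of $K_{3,3}$. The corresponding cycle in the model equals $\partial z$ for some $z\in\mathcal Z$. Let $\hat z$ be the set of sheets $U$ over $I_4\times J$ with $\deg_U(z)=1$.

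Apply (†) to a node and the half-strip defining it. The degree is constant there and vanishes when $|x|$ is large. Hence an even number of edges of $\hat z$ meet this node. Thus $\hat z$ lies in the cycle space of $\Gamma$.

Next apply (†) with $S=[2\sigma,w-2\sigma]\times(-\infty,\sigma]$, taking for $U$ the vertices of $G_S$ whose nearest model vertices lie on $P_e$. Move $p$ vertically from $y<0$ into $I_4\times J$. It crosses one edge of $\partial z$ in $U$ if $e\in\gamma$, and none otherwise. So $\hat z$ maps to $\gamma$, proving the claim.

Suppose $\Gamma$ has maximum degree at most two. Then its cycles are edge-disjoint. By Step 1, their images include a basis of the four-dimensional cycle space of $K_{3,3}$ that uses each edge at most twice. These four elements and their sum still use each edge at most twice. Each of the five has at least four edges, giving $20\le18$. So some node of $\Gamma$ contains three sheets over $I_4\times J$.

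**Step 4. The minor.**

Consider rows $2,4,\dots,\lambda-2$. Since $\lambda/2-1\ge2\binom{18}{3}m$, there are $m$ of them in which Step 3 gives a node $Y_J$ on the same side and with the same three indices, say $1,2,3$. Put $I^*=I_6$ if these nodes are left nodes, and $I^*=I_2$ otherwise.

Take as branch sets the $m$ nodes $Y_J$ and the three sets $U^i(I^*\times J^\circ)$. Take as edge sets the $U^i(I^\circ\times J)$. The required incidences hold by Step 2. Sets with different indices $i$ lie in different $U^i$. Sets from different rows differ by at least $b$ in $y$. The two kinds of branch set differ by at least $a$ in $x$. This is a $K$-fat $K_{3,m}$, a contradiction. ∎

## 5. Ordering a ring

**In Sections 5 and 6, assume also that $G$ has no $K$-fat $K_{3,3}$.** Fix a vertex $o$, let $h=d(\cdot,o)$, and put $c=1600K$.

**Proposition 9.** *Every finite subset $R$ of a ring at level $j$ has a linear order with the following property.*

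> **(NC)** *If $A,B$ are connected subsets of $G[h\ge j]$ with $d(A,B)\ge c$, then there are no $v_1<v_2<v_3<v_4$ in $R$ with $v_1,v_3\in A$ and $v_2,v_4\in B$.*

The end of the proof adapts the exclusion of fat theta graphs from annuli used by Fujiwara and Papasoglu [11].

*Proof.* Put $D=100K$. If $j<D$, the ring has diameter less than $c$ and any order works. Otherwise, choose a maximal set $N\subseteq R$ with pairwise distances at least $D$. For $x\in N$, take a vertical path $P_x$ from $x$ to level $j-20K$. These paths are pairwise at least $60K$ apart.

*Claim. No connected set $W$ with heights in $[j-17K,j-3K]$ is at distance exactly $K$ from three of the $P_x$.*

Otherwise there is a $K$-fat $K_{3,3}$. One side consists of $W$, the ring containing $R$, and $\{h\le j-20K\}$. The other consists of the three paths $P_x[j-19K,j-K]$. The edges are the top and bottom segments of length $K$ of these $P_x$, and geodesics of length $K$ from $W$ to them. This proves the claim.

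Apply Lemma 4 at level $\mu=j-10K$. By the claim, $\tau$ has no subtree with three leaves. So it is a path, and it orders $N$. Assign each $v\in R$ to some $\nu(v)\in N$ with $d(v,\nu(v))<D$. Order $R$ according to $\nu$, breaking ties arbitrarily.

Suppose (NC) fails, and put $x_i=\nu(v_i)$. As $c=16D$, we have $x_1<x_2<x_3<x_4$. For $i=1,2,3$, let $L_i$ be the set given by Lemma 4 for the $x_i$–$x_{i+1}$ subpath of $\tau$. It is at distance at least $K$ from all four paths $P_{x_k}$, with equality for $k=i,i+1$.

Add to $A$ the balls of radius $2D$ about $v_1,v_3$ to obtain $A^+$. Define $B^+$ similarly. These sets are connected, have heights at least $j-2D$, and are at distance at least $12D$. The $8K$-neighbourhood of $P_{x_k}$ lies in $A^+$ for odd $k$ and in $B^+$ for even $k$. Thus $L_i$ meets both sets, and contains a path $M_i$ at distance exactly $K$ from each.

The paths $M_i$ are pairwise at distance at least $7K$. Indeed, a shorter path from $M_i$ to $M_k$ would have heights within $5K$ of $\mu$ and stay at distance at least $K$ from the four vertical paths. Its union with $L_i\cup L_k$ would contradict the claim.

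Choose $q_i\in M_i$ with $d(q_i,A^+)=6D$, so that $d(q_i,B^+)\ge6D$. Let $V_i$ be a vertical path from $q_i$ to $o$. Each vertex of $V_i$ is within $3D$ of $q_i$ or has height below $j-3D$. So $d(V_i,A^+\cup B^+)\ge D$.

We obtain a $K$-fat $K_{3,3}$ with branch sets $A^+$, $B^+$, $\bigcup_iV_i[0,\mu-2K]$ on one side and $M_1,M_2,M_3$ on the other. The edges are geodesics of length $K$ from $M_i$ to $A^+$ and $B^+$, and the remaining top parts of the $V_i$, which have length at most $3K$. This is a contradiction. ∎

## 6. The drawing

**Proposition 10.** *There is a planar graph $\Pi$ containing $V(G)$ as a $162$-dense set of vertices such that, on $V(G)$, we have $d_\Pi\le162\,d_G$ and $d_G\le O(K)\,d_\Pi$.*

All implied constants in this section are absolute. Put $\Lambda=10c$, and call two vertices *far* if their distance is at least $15\Lambda$. Give each vertex other than $o$ a *parent*: a neighbour one level lower. For $j\le h(v)$, write $v|j$ for the ancestor of $v$ at level $j$.

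Call a finite induced subgraph $H\ni o$ *admissible* if it is closed under taking parents and meets every ring in a connected or empty set. Every finite vertex set lies in an admissible subgraph: work downwards through the levels, adding paths inside rings and then parents.

Fix an admissible $H$. Its *rings* are its nonempty intersections with the rings of $G$. Order each by Proposition 9. We also regard these orders as cyclic orders. A vertex $v$ lies *over* a ring $R$ at level $j$ if $v|j\in R$. Distances are still measured in $G$.

### 6.1 Comparing two levels

**Lemma 11.** *Let $v_1,\dots,v_4\in H$ be pairwise far, have heights at most $j+2\Lambda$, and lie in one component $W$ of $G[h\ge j+2\Lambda-2c]$. Then their ancestors at levels $j$ and $j+\Lambda$ have the same cyclic order, up to reversal.*

*Proof.* Let $P_i$ be the ancestor path from $v_i$ to level $j$. These paths are at least $11\Lambda$ apart. Apply Lemma 4 with $c$ in place of $K$, at level $j+\Lambda+2c$.

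Consider an edge of $\tau$, say $12$. It gives a connected set with heights in $[j+\Lambda,j+\Lambda+4c]$ that meets $P_1,P_2$ and is at distance at least $c$ from $P_3\cup P_4$. For $s\in\{j,j+\Lambda\}$, extend this set down $P_1$ and $P_2$ to level $s$. Extend $W$ down $P_3$ and $P_4$ to level $s$. The two resulting sets are at distance at least $c$. By (NC), the pairs $\{1,2\}$ and $\{3,4\}$ do not alternate at either level.

Four cyclically ordered points have three pairings. Exactly one alternates, and it determines the order up to reversal. The edges of $\tau$ belong to at least two pairings. So the alternating pairing is the same at both levels. ∎

In the next lemma, elements carry labels in $V(G)$. They are called far when their labels are.

**Lemma 12.** *Let $T$ be a finite labelled set containing four **base elements** with labels pairwise at distance at least $30\Lambda$. Let $\alpha,\beta:T\to\mathbb R/\mathbb Z$ each take distinct values on far pairs. Suppose they give the same cyclic order, up to reversal, to any four pairwise far elements. After replacing $\beta$ by $-\beta$ if necessary, there are curves across $(\mathbb R/\mathbb Z)\times[0,1]$ from $(\alpha(p),0)$ to $(\beta(p),1)$ such that far elements have disjoint curves.*

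*Proof.* Every element is far from all but at most one base element. Give a pairwise far triple the sign $+$ if $\alpha$ and $\beta$ orient it in the same way, and $-$ otherwise. Triples in a common pairwise far quadruple have the same sign.

For any triple, some base element is far from all three members. We can therefore replace its members by base elements, one at a time, without changing its sign. So all signs agree, and we may assume they are $+$.

Write $\{\cdot\}$ for the fractional part. For far $p,q$, put
$$\delta(p,q)=\{\beta(q)-\beta(p)\}-\{\alpha(q)-\alpha(p)\}.$$
This function is antisymmetric. Since orientations agree, $\delta(p,q)+\delta(q,r)=\delta(p,r)$ on pairwise far triples.

For one base element $b_0$, choose a real number $f(b_0)\equiv\beta(b_0)-\alpha(b_0)\pmod 1$. For the other base elements $b$, put $f(b)=f(b_0)+\delta(b_0,b)$. For any other $p$, put $f(p)=f(b)+\delta(b,p)$, where $b$ is a base element far from $p$. The triple identity shows that this is independent of $b$. Also $f\equiv\beta-\alpha\pmod 1$. For far $p,q$, using a base element far from both gives $f(q)-f(p)=\delta(p,q)$.

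Use the curves $s\mapsto(\alpha(p)+sf(p),s)$. For far $p,q$, the difference of their first coordinates is represented by $\{\alpha(q)-\alpha(p)\}+s\delta(p,q)$. This stays in $(0,1)$, so the curves are disjoint. ∎

### 6.2 Trimming

Fix a ring $R$ of $H$ at level $j$, and place its vertices in order on a circle. For a ring $C$ of $H$ at level $j+2\Lambda$ over $R$, put $F_1(C)=\{v|j:v\in C\}$. For $i=1,2$, let $F_{i+1}(C)$ consist of the elements of $F_i(C)$ that are far from both its least and its greatest element. If $F_i(C)$ is empty, so is $F_{i+1}(C)$.

**Lemma 13.** *If $C,C'$ are two such rings and $d(C,C')\ge2c$, then $F_3(C)$ and $F_3(C')$ have disjoint convex hulls.*

*Proof.* Suppose the hulls meet. By symmetry, assume $\min F_1(C')\le\min F_1(C)$. Let $l_i,r_i$ be the least and greatest elements of $F_i(C)$, so $l_1<l_2<l_3\le r_3<r_2<r_1$. We first show:

> $(*)$ If $x,y\in F_1(C')$ are both at distance at least $5\Lambda$ from $\{l_i,r_i\}$, then both or neither lie in $[l_i,r_i]$.

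Extend $C$ by ancestor paths down to $l_i,r_i$, and extend $C'$ by ancestor paths down to $x,y$. Paths in different extensions are at least $\Lambda$ apart. A vertex $s$ steps down one of these paths is at distance at least $\max(s,2c-s)\ge c$ from the other ring. So (NC) applies and gives $(*)$.

Since the hulls meet, $F_1(C')$ meets $[l_3,r_3]$. A path in $C'$ therefore gives a sequence in $F_1(C')$ that starts at or before $l_1$, ends in $[l_3,r_3]$, and has consecutive terms at distance at most $4\Lambda+1$.

Let $x$ be its last term outside the open interval $(l_1,r_1)$. Applying $(*)$ to $x$ and its successor gives $d(x,\{l_1,r_1\})<10\Lambda$. Let $y$ be its first term in $[l_3,r_3]$. Applying $(*)$ to $y$ and its predecessor gives $d(y,\{l_3,r_3\})<10\Lambda$.

The vertices $l_2,r_2$ are far from $l_1,r_1,l_3,r_3$. So $x$ and $y$ contradict $(*)$ for $i=2$. ∎

Call $v\in C$ a *port* if $v|j\in F_3(C)$. Call $C$ *large* if it has four ports pairwise at distance at least $30\Lambda$, and *small* otherwise.

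The non-ports of $C$ are covered by four balls of radius $17\Lambda$. A small ring is covered by seven balls of radius $30\Lambda$. For a small ring, we now discard its ports and designate one arbitrary vertex as its only port. A connected set covered by $n$ balls of radius $r$ has diameter at most $n(2r+1)$. Hence, for both kinds of ring:

> **(P)** Every vertex of $C$ is joined to a port by a path in $C$ of diameter $O(\Lambda)$.

### 6.3 Construction

A *drawing* is a finite family of curves in a closed disc, each labelled by a vertex of $G$. Curves may cross or overlap. A *chain* is a sequence of curves in which consecutive curves meet.

For every ring $R$ of $H$ at a level $j$ divisible by $\Lambda$, we construct a drawing $\Delta(R)$ with the following properties, by downward induction on $j$.

* **(D1)** Curves that meet have labels at distance at most $30\Lambda$.
* **(D2)** The boundary circle contains disjoint arcs $I_x$ $(x\in R)$ in the order of $R$. Each $I_x$ is a curve labelled $x$. The other curves meet the circle in finitely many points.
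* **(D3)** If $uv$ is an edge of $H$ whose ends lie over $R$ and have heights at most $j+2\Lambda$, then a chain with labels within $30\Lambda$ of $u$ joins $I_{u|j}$ to $I_{v|j}$.
* **(D4)** Each ring $C$ at level $j+2\Lambda$ over $R$ is assigned a copy of $\Delta(R')$ inside $\Delta(R)$, where $R'$ is the ring at level $j+\Lambda$ below $C$. For every $v\in C$, a chain with labels within $O(\Lambda)$ of $v$ joins $I_{v|j}$ to the arc $I_{v|(j+\Lambda)}$ of that copy.

**Chords.** Draw the arcs $I_x$, and identify each $x$ with the midpoint of $I_x$. For each edge $e=uv$ as in (D3) with $u|j\ne v|j$, draw a straight chord from $I_{u|j}$ to $I_{v|j}$, labelled by an end of $e$. Choose the endpoints of the chords distinct, different from the midpoints, and in general position.

The *arch* of $e$ consists of $e$ and the ancestor paths from its ends to level $j$. It lies within distance $2\Lambda+1$ of either end. By (NC) applied to arches, chords whose labels are at least $5\Lambda$ apart are disjoint.

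**Polygons.** Consider the large rings at level $j+2\Lambda$ over $R$. Join two of them if the convex hulls of their sets $F_3$ meet, and call the resulting components *classes*. To each class associate the polygon $\Omega$ that is the convex hull of the union of its sets $F_3$.

Different classes have disjoint polygons. Indeed, their unions of hulls are disjoint path-connected subsets of the disc, so their points on the circle cannot alternate.

Fix a class and its polygon $\Omega$. By Lemma 13, its rings can be joined by paths of length less than $2c$ into a connected set $A$ with heights at least $j+2\Lambda-c$. By Lemma 3, they lie over a single ring $R'$ at level $j+\Lambda$.

Each chord meeting $\Omega$ crosses $\partial\Omega$ twice. Call it *high* if its arch is at distance less than $c$ from $A$, and *low* otherwise. Define labelled *terminals* on $\partial\Omega$ as follows.

* Each port $v$ of a ring in the class gives a terminal at the corner $v|j$, labelled $v$.
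* Each high chord, say of $uv$, gives terminals at its two crossing points. The one first reached from $I_{u|j}$ is labelled $u$, and the other is labelled $v$.

All terminal labels lie in the component of $G[h\ge j+2\Lambda-2c]$ containing $A$. In particular, they lie over $R'$.

A terminal labelled $v$ has a *leg* to $I_{v|j}$: either a single point, or the part of its chord leading away from $\Omega$. Far terminals have disjoint legs. So any four pairwise far terminals occur around $\Omega$ in the order of the level-$j$ ancestors of their labels.

Delete the parts of all chords in the interior of $\Omega$. Place a copy of $\Delta(R')$ there, and assign it to all rings of the class. A large ring supplies four base terminals, so Lemmas 11 and 12 apply to the annulus between $\partial\Omega$ and this copy. After reflecting the copy if necessary, join each terminal labelled $v$ to $I_{v|(j+\Lambda)}$ by a curve labelled $v$, so that far terminals have disjoint curves. Choose the inner endpoints to avoid all other curves of the copy.

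By (D3) for $R'$, this reconnects every high chord through $\Omega$ by a chain of the kind required in (D3).

**Low chords.** Consider a low chord labelled $u$. For each terminal whose label is far from $u$, enlarge $A$ as follows. If the terminal comes from a port, add the ancestor path from that port to level $j$. If it comes from a high chord, add its arch and a path of length less than $c$ joining that arch to $A$.

Each addition lies within $3\Lambda$ of the terminal's label. So the enlarged set is connected, lies in $G[h\ge j]$, and is still at distance at least $c$ from the arch of the low chord. By (NC), the legs of all these terminals end on the same side of the low chord. These legs do not meet that chord, so the terminals themselves lie on that side.

Consequently one of the two arcs of $\partial\Omega$ cut off by the chord contains no terminal far from $u$. Add this arc as a curve labelled $u$, and call it a *detour*. It reconnects the chord.

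Two detours in $\partial\Omega$ with labels at least $30\Lambda$ apart are disjoint. Their chords are disjoint, so otherwise the detours would be nested or would cover $\partial\Omega$. If they are nested, both contain a corner of $\Omega$, and hence a terminal. Its label is at distance less than $15\Lambda$ from both detour labels, which is impossible. They cannot cover $\partial\Omega$, because some base terminal is far from both labels.

Perform these operations for every class.

**Small rings.** Let $C$ be small, with port $v$, and let $R'$ be the ring at level $j+\Lambda$ below it. Choose a point of $I_{v|j}$ lying on no other curve and in no polygon. In the free space beside it, place a small copy of $\Delta(R')$ and assign it to $C$. Join $I_{v|j}$ to its arc $I_{v|(j+\Lambda)}$ by a curve labelled $v$ that meets no other curve.

**Verification.** Property (D2) is immediate. Property (D3) holds because every interrupted chord was reconnected using labels within $30\Lambda$ of either given end of its edge.

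For (D1), we have checked intersections between two chords, between two annulus curves, and between two detours. Intersections within a copy are covered by induction. A low chord meets $\partial\Omega$ only on its own detour. Every other intersection with a detour occurs at a terminal on that detour, and so involves labels at most $17\Lambda$ apart. The remaining intersections are the prescribed attachments of curves, where the labels are at most $2\Lambda+1$ apart.

For (D4), take a path as in (P) from $v$ to a port $w$. Apply (D3) along this path in $\Delta(R)$. Follow the curve from $I_{w|j}$ into the assigned copy. Then apply (D3) backwards along the path in that copy. All labels used are within $O(\Lambda)$ of $v$. This completes the induction. No constant grows with the number of levels.

### 6.4 Proof of Proposition 10

Work in $\Delta(\{o\})$. Give each ring at a positive level divisible by $\Lambda$ a *home*. At level $\Lambda$, the home is the whole drawing. If $C$ is at level $j+2\Lambda$ and $R'$ is the ring at level $j+\Lambda$ below it, the home of $C$ is the copy assigned to $C$ by (D4) inside the home of $R'$.

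Let $v\in H$. If $j+\Lambda\le h(v)<j+2\Lambda$, where $j\ge0$ is divisible by $\Lambda$, let $\pi(v)$ be the arc $I_{v|j}$ in the home of the ring containing $v|(j+\Lambda)$. If $h(v)<\Lambda$, let $\pi(v)=I_o$.

There is $M=O(\Lambda)$ such that, for every edge $uv$ of $H$, a chain with labels within $M$ of $u$ joins $\pi(u)$ to $\pi(v)$. This follows from (D3) if the two arcs belong to the same home, and from (D3) and (D4) otherwise. Take $M\ge30\Lambda$.

For $v\in H$, form the union of all curves with labels within $M$ of $v$. Let $S_v$ be its path component containing $\pi(v)$. If $uv\in E(H)$, then $S_u$ meets $S_v$. If $S_u$ meets $S_v$, then $d_G(u,v)\le3M$ by (D1). Theorem D now gives a planar graph $\Pi_H$ on $V(H)$ such that
$$d_{\Pi_H}(u,v)\le162\quad(uv\in E(H)),\qquad d_G\le O(K)\,d_{\Pi_H}\ \text{ on }V(H).\tag{1}$$

If $G$ is finite, take $H=G$. Otherwise, introduce symbols $p_{e,0}=u,\ p_{e,1},\dots,p_{e,162}=v$ for each edge $e=uv$ of $G$. For each admissible $H$ containing $e$, map these symbols to a walk in $\Pi_H$, allowing stationary steps.

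The admissible subgraphs are directed by inclusion. Choose an ultrafilter containing all the sets $\{H:H\supseteq H_0\}$. Identify two symbols if their images agree for almost all $H$. Join distinct classes that contain consecutive symbols, and call the resulting graph $\Pi$.

Every finite subgraph of $\Pi$ embeds in some $\Pi_H$ by a map fixing its vertices from $V(G)$. So $\Pi$ is planar and inherits the second inequality in (1). The other assertions hold by construction. ∎

## 7. Proofs of the main results

One more lemma is needed when the excluded graph is a forest.

**Lemma 14.** *For every finite forest $X$ there is $D$ such that every forest $F$ with no $3$-fat $X$ can be made $X$-minor-free by contracting disjoint subtrees of diameter at most $D$.*

*Proof.* Root each component of $F$, and let $F_v$ be the subtree consisting of $v$ and its descendants. The *type* of $v$ is the set of rooted trees on at most $10|V(X)|$ vertices, up to isomorphism, that have a minor model in $F_v$ with $v$ in the root branch set. Types can only shrink on passing to descendants, and the number of types is bounded in terms of $X$.

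Call the edge from $v$ to its parent *good* if some descendant $v'$ at distance $9$ from $v$ has the same type as $v$. Every sufficiently long path leading away from a root contains a good edge. So the components formed by the other edges have bounded diameter. Contract these components.

Suppose the resulting forest has an $X$ minor. Enlarge the branch sets until they partition the components they meet. This gives a model in $F$ of a forest $X^+\supseteq X$ on $V(X)$. All its edges are represented by good edges, and different components of $X^+$ lie in different components of $F$.

Process these edges in order of decreasing depth. Let the current edge join $v$ to its parent $u$. The part of the current model in $F_v$ represents a rooted tree in the type of $v$. Replace it by a model of the same rooted tree in $F_{v'}$. Use the $u$–$v'$ path to subdivide the current edge nine times. No unprocessed edge is affected, and the modelled forest never has more than $10|V(X)|$ vertices.

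Finally, every edge of $X^+$ is represented by a path of length at least $10$. On each path, choose as edge set a subpath of length $3$ at distance at least $3$ from both ends. Add the rest of the path to the two branch sets. The model meets each component of $F$ in a connected or empty set, so distances between its parts are realised inside it. It is therefore $3$-fat, a contradiction. ∎

**Proof of Theorem 1.** Put $q=\max(K,\kappa)$. Following [9], pass to the power $G^q$, whose metric is $\lceil d_G/q\rceil$.

The cycle space of $G^q$ is generated by triangles. Indeed, each of its edges differs from a path of $G$ by a sum of triangles, and each cycle of $G$ of length at most $\kappa$ spans a clique in $G^q$.

Also, $G^q$ has no $3$-fat $X$. A connected set of $G^q$ extends to a connected set of $G$ within its $q/2$-neighbourhood. Sets at distance at least $3$ in $G^q$ remain more than $q$ apart in $G$ after this extension.

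It therefore suffices to treat a graph $G$ whose cycle space is generated by triangles and which has no $3$-fat $X$, with constants depending only on $X$.

Suppose first that $X$ is non-planar, and put $t=|V(X)|$. Then $G$ has no $3$-fat $K_t$. By Propositions 7 and 8, it has no $K'$-fat $K_{3,3}$ for some $K'=K'(t)$. Apply Proposition 10 to each component. The resulting planar graph has no $X$ minor.

Suppose now that $X$ is planar. Choose a root in each component of $G$. By Proposition 6, all rings have diameter at most some $D=D(X)$. Contract every ring. By Lemma 3, each ring at a positive level is adjacent to exactly one ring at the level below, so the quotient $F$ is a forest. The quotient map satisfies
$$d_F\le d_G\le(D+1)\,d_F+D.$$
If $X$ contains a cycle, we are done. Otherwise, $F$ has no $3$-fat $X$, since the preimage of such a model would be $3$-fat in $G$. Lemma 14 finishes the proof. ∎

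**Proof of Corollary 2.** Part 1 follows from Theorem 1. It covers hyperbolic graphs because geodesic cycles generate the cycle space and have bounded length in a hyperbolic graph.

For part 2, fat models in $Y$ are defined using path-connected sets. Let $G$ be the graph on $Y$ in which distinct points at distance less than $1$ are adjacent. Then $d_Y\le d_G\le d_Y+1$. Realise each edge by a path in $Y$ of length less than $1$. A $(K+2)$-fat model in $G$ then gives a $K$-fat model in $Y$.

Each cycle of $G$ gives a loop in $Y$, which bounds a singular $2$-chain modulo 2. Subdivide this chain until its simplices have diameter less than $1$. This expresses a subdivision of the cycle as a sum of triangles of $G$. Each original edge spans a clique together with its subdivision points, so the original cycle is also a sum of triangles. Part 1 now applies to $G$. ∎
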